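\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Discrepancy of Kronecker sequences]{A Weak Law for the Discrepancy of Kronecker Sequences in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11K38, 11K60, 60F05, 37A44.}
\keywords{Discrepancy, toral translations, small divisors, heavy tails, entropy, lattice rules.}

\begin{abstract}
For a random translation of the $d$-dimensional torus, $d\geq2$, we show that the discrepancy of the first $N$ points of an orbit, divided by $(\log N)^{d}\log\log N$, converges in probability to an explicit positive constant. For $d=2$ the constant is $1/(12\zeta(3))$. This extends a theorem which Kesten proved for the circle in 1964. The main step is a cancellation estimate for small divisors which is uniform over all boxes, and which we derive from entropy inequalities. As an application, we determine the asymptotic discrepancy of a typical rank-one lattice rule of prime order in every dimension $d+1\geq3$.
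\end{abstract}
\maketitle

\section{Introduction}

Orbits of a translation $x\mapsto x+\alpha$ of the torus $\T^{d}$, known as \emph{Kronecker sequences}, are the oldest examples of equidistributed sequences. The quality of their equidistribution is measured by the \emph{discrepancy}
\[
\Delta_{N}(\alpha):=\sup_{B}\Big|\sum_{m=1}^{N}1_{B}(m\alpha)-N\lambda(B)\Big|,
\]
where $B$ ranges over all boxes with sides parallel to the axes, and $\lambda$ is Lebesgue measure. For $d=1$ its typical size is known precisely. Kesten \cite{K2} proved that, for uniformly distributed $\alpha$,
\begin{equation}
\frac{\Delta_{N}(\alpha)}{\log N\,\log\log N}\longrightarrow\frac{2}{\pi^{2}}\quad\text{in probability.}\label{Eq_Kesten}
\end{equation}
The factor $\log\log N$ reflects the heavy tails of the continued fraction digits of $\alpha$.

For $d\geq2$ continued fractions are not available. Improving a bound of Schmidt \cite{Sch}, Beck \cite{B} showed that, for positive increasing $\psi$, one has $\Delta_{N}(\alpha)=O((\log N)^{d}\psi(\log\log N))$ for almost every $\alpha$ iff $\sum_{j}1/\psi(j)<\infty$. The lower bound in this theorem concerns exceptional values of $N$ which depend on $\alpha$. For a single, randomly chosen and slightly deformed box, Dolgopyat and Fayad \cite{DF2} obtained a Cauchy limit law on the smaller scale $(\log N)^{d}$, extending \cite{K1}. (See \cite{DF1} for a survey of this circle of problems.) These results do not determine the order of $\Delta_{N}(\alpha)$ for given $N$ and typical $\alpha$. To our knowledge it has remained open whether (\ref{Eq_Kesten}) has a counterpart in any dimension $d\geq2$.

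The main result of this article, Theorem \ref{T_Main} below, settles this question. For every $d\geq2$,
\[
\frac{\Delta_{N}(\alpha)}{(\log N)^{d}\log\log N}\longrightarrow\frac{E_{d+1}}{2\,d!\,(d+1)!\,\zeta(d+1)}\quad\text{in probability,}
\]
where $E_{2},E_{3},E_{4},E_{5},\ldots=1,2,5,16,\ldots$ are the Euler zigzag numbers.

The proof has to deal with a phenomenon which is absent on the circle. In the Fourier expansion of the discrepancy, the $j$th largest term is of order $(\log N)^{d}/j$, and about $(\log N)^{d}$ terms matter. If $d=1$, a suitable interval makes almost all of the relevant terms extremal at once. But a box only offers $O(\log N)$ relevant binary digits. We show that for $d\geq2$ the largest $(\log N)^{1-o(1)}$ terms can be made extremal, while those beyond rank $(\log N)^{1+o(1)}$ cancel \emph{for all boxes simultaneously}. The latter assertion is Theorem \ref{T_Cancel}. It is not a consequence of independence, since $\alpha$ itself only has $O(\log N)$ relevant digits.

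In a final section we apply Theorem \ref{T_Cancel} to rank-one lattice rules. Bykovskii \cite{By} proved that in dimension $d+1$ there are $N$-point rules with discrepancy $O((\log N)^{d}\log\log N)$. Theorem \ref{T_Lattice} shows that, for prime $N$, this is the exact order for almost all rules, and identifies the constant.

As in \cite{B}, \cite{DF2} and \cite{Sk}, we start from Fourier series and small divisors. The cancellation estimate, however, is proved by an entropy argument. This is a finitary relative of the product structure of entropy for higher rank diagonal actions, due to Einsiedler and Katok \cite{EK}, and of its use for joinings by Einsiedler and Lindenstrauss \cite{EL}. That higher rank leads to statements about almost every lattice and \emph{all} of its translates is known from the work of Shapira \cite{Sh}. The passage from small mutual information to cancellation resembles a step in \cite{T}. No result of these papers is needed below.

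\section{Background and Main results}

Throughout, $d\geq2$ is fixed, $\alpha$ is uniformly distributed on $[0,1)^{d}$, and
\[
n:=\lfloor\log_{2}N\rfloor,\qquad\ell_{N}:=(\log N)^{d}\log\log N,\qquad\kappa_{d}:=\frac{2^{d}}{d!\,\zeta(d+1)}.
\]
We write $e(y):=e^{2\pi iy}$, and $\Vert y\Vert$ is the distance from $y$ to $\Z$. For a vector $j$ with non-negative entries, $|j|$ is the sum of the entries. Constants $C$ depend only on $d$ and on the parameters shown as subscripts. The notation $V_{N}=O_{P}(a_{N})$ means that $(V_{N}/a_{N})$ is tight.

\head{Discrepancy.} For a box $B=\prod_{i}[u_{i},v_{i})\subseteq[0,1)^{d}$ let
\[
D_{N}(\alpha,B):=\sum_{m=1}^{N}1_{B}(m\alpha)-N\lambda(B),
\]
so that $\Delta_{N}(\alpha)=\sup_{B}|D_{N}(\alpha,B)|$. The \emph{star discrepancy} $\Delta_{N}^{\ast}(\alpha)$ is the same supremum over boxes with $u=0$.

\head{Small divisors.} Let $\Z_{\ast}:=\Z\setminus\{0\}$. For $0\neq k\in\Z^{d}$ write $k\cdot\alpha=k_{0}+\theta_{k}$ with $k_{0}\in\Z$ and $\theta_{k}\in[-\frac12,\frac12)$, and put
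\[
r(k):=\prod_{i=1}^{d}\max(1,|k_{i}|),\qquad P_{k}:=r(k)\,|\theta_{k}|.
\]
Each $\theta_{k}$ is uniformly distributed, and $\theta_{k},\theta_{k'}$ are independent unless $k$ and $k'$ are parallel. For a finite set $S$ of frequencies and $0<p<p'$ we thus have
\begin{equation}
\Pr\Big[\min_{k\in S}P_{k}\leq p\Big]\leq\sum_{k\in S}\frac{2p}{r(k)},\qquad
\E\sum_{k\in S}\frac{1_{\{p<P_{k}\leq p'\}}}{P_{k}}\leq\sum_{k\in S}\frac{2\log(p'/p)}{r(k)}.\label{Eq_First}
\end{equation}
For $k\in\Z_{\ast}^{d}$ let $t=t(k)$ be the vector with entries $t_{i}:=\lfloor\log_{2}|k_{i}|\rfloor$. The sum of $1/r(k)$ over a \emph{dyadic block}, that is, a level set of $t$, is at most $2^{d}$. We also use the elementary estimates
\begin{equation}
\sum_{k\in\Z_{\ast}^{d},\,r(k)\leq X}\frac{1}{r(k)}\sim\frac{2^{d}(\log X)^{d}}{d!},\qquad
\sum_{\substack{k\in\Z_{\ast}^{d},\,r(k)\leq2^{n}\\ \gcd(k)>L}}\frac{1}{r(k)}\leq Cn^{d}\sum_{q>L}q^{-d}\leq\frac{Cn^{d}}{L},\label{Eq_Sums}
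\end{equation}
where $\gcd(k):=\gcd(k_{1},\ldots,k_{d})$.

\head{The profile of a resonance.} The joint contribution of a frequency and its multiples will be described by the continuous real function
\begin{equation}
\Psi(\tau;u,v):=\sum_{j\in\Z_{\ast}}\frac{e(j\tau)-1}{2\pi ij}\prod_{l=1}^{d}\frac{e(-ju_{l})-e(-jv_{l})}{2\pi ij}\label{Eq_Psi}
\end{equation}
on $\T\times\T^{d}\times\T^{d}$. If $I_{l}$ is the arc from $u_{l}$ to $v_{l}$, and $\tau\in[0,1]$, then Parseval's identity gives
\begin{equation}
\Psi(\tau;u,v)=\int_{0}^{\tau}F(y)\,dy,\quad\text{where }F:=1_{I_{1}}\ast\cdots\ast1_{I_{d}}-\prod_{l}\lambda(I_{l}).\label{Eq_Conv}
\end{equation}
Let $M(\tau):=\max_{u,v}|\Psi(\tau;u,v)|$. Both values $\pm M(\tau)$ are attained, since exchanging $u_{1}$ and $v_{1}$ changes the sign of $\Psi$.

The \emph{Euler zigzag numbers} are defined by $\sec y+\tan y=\sum_{s\geq0}E_{s}y^{s}/s!$. They satisfy (see \cite{El})
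\begin{equation}
\sum_{j\geq1}\Big(\frac{\sin(\pi j/2)}{\pi j}\Big)^{s+1}=\frac{E_{s}}{2^{s+2}\,s!}\quad\text{for }s\geq1.\label{Eq_Euler}
\end{equation}

\head{Uniform cancellation.} The core of the paper is the following estimate. Note that the triangle inequality only gives $O(\varepsilon_{n}n^{d})$.

\begin{theorem}[\textbf{Uniform cancellation of small divisors}]\label{T_Cancel}
Let $d\geq2$, and let $\varepsilon_{n}\in(0,1]$ be integer powers of $2$ with $\varepsilon_{n}n^{d-1}\rightarrow\infty$. For each $n$ and each $k\in\Z_{\ast}^{d}$ with $r(k)\leq2^{n}$, let $f_{k}=f_{n,k}:\T\rightarrow\R$ be an odd function of total variation at most $1$, with $f_{k}(\theta)=0$ for $\Vert\theta\Vert>\varepsilon_{n}/r(k)$. Then
\[
\E\sup_{x\in\T^{d}}\Big|\sum_{k}f_{k}(k\cdot\alpha)\,e(k\cdot x)\Big|=o(\varepsilon_{n}n^{d})\quad\text{as }n\rightarrow\infty.
\]
\end{theorem}

As the sequences $(\varepsilon_{n})$ and $(f_{n,k})$ are arbitrary, the estimate is automatically uniform in the $f_{k}$ and in $\varepsilon_{n}\in[n^{1-d+\delta},1]$, for every fixed $\delta>0$.

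\head{The weak law.} With the help of this estimate we prove

\begin{theorem}[\textbf{Weak law for the discrepancy}]\label{T_Main}
For every $d\geq2$, as $N\rightarrow\infty$,
\[
\frac{\Delta_{N}(\alpha)}{\ell_{N}}\longrightarrow c_{d}:=\frac{E_{d+1}}{2\,d!\,(d+1)!\,\zeta(d+1)}\quad\text{in probability.}
\]
Moreover, $\Delta_{N}^{\ast}(\alpha)/\ell_{N}$ converges in probability to
\[
c_{d}^{\ast}:=\frac{\kappa_{d}}{2}\int_{0}^{1}\Big(\max_{v}\Psi(\tau;0,v)-\min_{v}\Psi(\tau;0,v)\Big)\,d\tau>0.
\]
\end{theorem}

\begin{remark}
In particular, $c_{2}=1/(12\zeta(3))$ and $c_{3}=25/(16\pi^{4})$. The proof gives $c_{d}=\kappa_{d}\int_{0}^{1}M(\tau)\,d\tau$. For $d=1$ one has $M(\tau)=\tau(1-\tau)$, and this expression becomes Kesten's constant $2/\pi^{2}$.
\end{remark}

\begin{remark}
By the divergence part of Beck's theorem, the convergence is not almost sure. We make no claim about the fluctuations of $\Delta_{N}$ around $c_{d}\ell_{N}$.
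\end{remark}

\section{Preparations and Statistics of Resonances}

\noindent\textbf{Reduction to small divisors.} We first remove all frequencies with $P_{k}\geq1$, using a dyadic decomposition of hyperbolic cross (Smolyak) type. For $k\in\Z_{\ast}^{d}$ and $B=\prod_{l}[u_{l},v_{l})$ let
\[
A_{k}(B):=\frac{e(N\theta_{k})-1}{2\pi i\theta_{k}}\prod_{l=1}^{d}\frac{e(-k_{l}u_{l})-e(-k_{l}v_{l})}{2\pi ik_{l}},\quad\text{so that }|A_{k}(B)|\leq\frac{1}{P_{k}}.
\]

\begin{lemma}[\textbf{Truncated Fourier expansion}]\label{L_Fourier}
There are weights $W(k,\theta)\in[0,1]$, depending on $n$, which are even in $\theta$, non-increasing in $|\theta|$, and satisfy
\begin{align*}
W(k,\theta)&=0\quad\text{unless }r(k)\leq2^{n},\ r(k)|\theta|<1\text{ and }|\theta|<\tfrac12,\\
W(k,\theta)&=1\quad\text{if }r(k)\leq4^{-d}2^{n}\text{ and }r(k)|\theta|\leq4^{-d-1},
\end{align*}
such that
\[
\sup_{B}\Big|D_{N}(\alpha,B)-\sum_{k\in\Z_{\ast}^{d}}W(k,\theta_{k})A_{k}(B)\Big|=O_{P}(n^{d}).
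\]
\end{lemma}

\begin{proof}
\textbf{(i)} Fix a smooth even function $\varphi$, non-increasing on $[0,\infty)$, with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. For $j\geq0$ let $S_{j}$ be the operator on functions on $\T$ with Fourier multiplier $\varphi(k/2^{j})$. Put $S_{-1}:=0$ and $Q_{j}:=S_{j}-S_{j-1}$. The kernel of $S_{j}$ has integral $1$ and decays rapidly on the scale $2^{-j}$. Hence, for $I=[u,v)$ and $j\geq0$,
\[
|(\mathrm{Id}-S_{j})1_{I}(y)|+|Q_{j}1_{I}(y)|\leq C\sum_{z\in\{u,v\}}(1+2^{j}\Vert y-z\Vert)^{-2}.
\]
For $j\in\mathbb{N}_{0}^{d}$ let $Q_{j}:=Q_{j_{1}}\otimes\cdots\otimes Q_{j_{d}}$ and $\omega_{j}(y):=\prod_{i}(1+2^{j_{i}}\Vert y_{i}\Vert)^{-2}$. Then
\begin{equation}
|Q_{j}1_{B}(y)|\leq C\sum_{z\text{ corner of }B}\omega_{j}(y-z).\label{Eq_Corner}
\end{equation}
Telescoping one coordinate at a time, we see that $\mathrm{Id}-\sum_{|j|\leq n}Q_{j}$ equals
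\[
\sum_{i=1}^{d}\ \sum_{j_{1}+\cdots+j_{i}=n}Q_{j_{1}}\otimes\cdots\otimes Q_{j_{i-1}}\otimes(\mathrm{Id}-S_{j_{i}})\otimes\mathrm{Id}\otimes\cdots\otimes\mathrm{Id}.
\]
Applied to $1_{B}$, each of these $O(n^{d-1})$ terms obeys the bound in (\ref{Eq_Corner}), with $j=(j_{1},\ldots,j_{i},0,\ldots,0)$ and $|j|=n$.

\textbf{(ii)} Let $R_{j}:=\#\{m\in\Z:|m|\leq2^{|j|},\ \Vert m\alpha_{i}\Vert\leq2^{-j_{i}}\text{ for all }i\}$. Since $m\alpha$ is uniform on $\T^{d}$ for $m\neq0$, we have $\E R_{j}\leq C$. Partition $\Z\times\T^{d}$ into cells with sides $2^{|j|},2^{-j_{1}},\ldots,2^{-j_{d}}$. Taking differences shows that each cell contains at most $R_{j}$ of the points $(m,m\alpha)$. Therefore, for all $m_{0}$ and $z$,
\begin{equation}
\sum_{m\in\Z}(1+2^{-|j|}|m-m_{0}|)^{-2}\,\omega_{j}(m\alpha-z)\leq CR_{j}.\label{Eq_Cells}
\end{equation}
As $Q_{0}1_{B}=\lambda(B)$ and $N<2^{n+1}$, it follows that, uniformly in $B$,
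\[
D_{N}(\alpha,B)=\sum_{0<|j|\leq n}\ \sum_{m\in\Z}1_{[1,N]}(m)\,Q_{j}1_{B}(m\alpha)+O_{P}(n^{d-1}).
\]

\textbf{(iii)} In the term with index $j$, convolve $1_{[1,N]}$ with the sequence whose Fourier transform is $\varphi(2^{|j|}\theta)$, $|\theta|\leq\frac12$. This changes its value at $m$ by at most $C\sum_{m_{0}\in\{0,N\}}(1+2^{-|j|}|m-m_{0}|)^{-2}$. By (\ref{Eq_Corner}) and (\ref{Eq_Cells}), the total error is at most $C\sum_{|j|\leq n}R_{j}=O_{P}(n^{d})$. Denoting the multiplier of $Q_{j}$ by $q_{j}(k)$, we are left with
\begin{equation}
\sum_{k\neq0}W(k,\theta_{k})\,\widehat{1_{B}}(k)\sum_{m=1}^{N}e(m\theta_{k}),\qquad W(k,\theta):=\sum_{0<|j|\leq n}q_{j}(k)\,\varphi(2^{|j|}\theta).\label{Eq_W}
\end{equation}
The $q_{j}(k)$ are non-negative, have sum $1$ over all $j$, and vanish unless $r(k)\leq2^{|j|}\leq4^{d}r(k)$. This gives the stated properties of $W$.

\textbf{(iv)} The $k$th term of (\ref{Eq_W}) has modulus at most $1/P_{k}$. Over frequencies with a vanishing coordinate and $r(k)\leq2^{n}$, the sum of $1/r(k)$ is $O(n^{d-1})$. So (\ref{Eq_First}), with $p=n^{-d}$ and $p'=1$, shows that these contribute $O_{P}(n^{d-1}\log n)$. For the others use
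\[
\sum_{m=1}^{N}e(m\theta)=\frac{e(N\theta)-1}{2\pi i\theta}+O(1).
\]
The resulting error is at most $C\sum_{k}1_{\{P_{k}\leq1\}}/r(k)$, which has bounded expectation.
\end{proof}

\noindent\textbf{Resonances.} Fix $\delta\in(0,\frac{1}{2d+2})$ and define
\[
p_{0}:=n^{-d-\delta},\qquad p_{1}:=n^{-d+\delta},\qquad p_{2}:=n^{1-d-\delta},
\]
while $p_{3}$ is the power of $2$ in $[n^{1-d+\delta},2n^{1-d+\delta})$. Call $k\in\Z_{\ast}^{d}$ \emph{reduced} if $k_{1}>0$ and $\gcd(k_{0},k_{1},\ldots,k_{d})=1$. The random set of \emph{resonances} is
\[
\Res:=\{k\text{ reduced}:\ r(k)\leq N^{1-\delta},\ \gcd(k)\leq\log n,\ p_{1}<P_{k}\leq p_{2}\}.
\]
Let $\sigma_{k}$ be the sign of $k_{1}\cdots k_{d}\theta_{k}$. We say that $k\in\Res$ is \emph{crowded} if, for some $i$, either $|k_{i}|\leq n$, or there is another $k'\in\Res$ with $1/n\leq|k_{i}'/k_{i}|\leq n$.

\begin{lemma}[\textbf{Law of large numbers for resonances}]\label{L_LLN}
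For every continuous function $G:\{\pm1\}\times\T\rightarrow\R$ we have, in $L_{2}$,
\[
\frac{1}{\ell_{N}}\sum_{k\in\Res}\frac{G(\sigma_{k},N\theta_{k})}{P_{k}}\longrightarrow(1-\delta)^{d}(1-2\delta)\,\frac{\kappa_{d}}{2}\int_{0}^{1}\big(G(1,\tau)+G(-1,\tau)\big)\,d\tau.
\]
Moreover, $\E\sum_{k\text{ crowded}}1/P_{k}=o(\ell_{N})$.
\end{lemma}

\begin{proof}
\textbf{(i)} Consider $k\in\Z_{\ast}^{d}$ with $k_{1}>0$, $r(k)\leq N^{1-\delta}$ and $q:=\gcd(k)\leq\log n$, and let $Y_{k}:=1_{\{k\in\Res\}}G(\sigma_{k},N\theta_{k})/P_{k}$. This is a function of the uniform variable $(k/q)\cdot\alpha$ mod $1$. In particular, $k_{0}$ mod $q$ and $\theta_{k}$ are independent and uniform. So $k$ is reduced with probability $\sum_{a\mid q}\mu(a)/a$, independently of $\theta_{k}$, where $\mu$ is the M\"obius function. Substituting $\tau=N\theta$, and using $Np_{1}/r(k)\geq1$ and periodicity of $G$, we get
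\[
\E Y_{k}=\frac{1}{r(k)}\sum_{a\mid q}\frac{\mu(a)}{a}\,\Big[\log\frac{p_{2}}{p_{1}}\int_{0}^{1}\big(G(1,\tau)+G(-1,\tau)\big)\,d\tau+O(1)\Big].
\]
Here $\log(p_{2}/p_{1})\sim(1-2\delta)\log\log N$. By (\ref{Eq_Sums}) and dominated convergence, the sum over $k$ of the factor in front of the bracket is asymptotic to
\[
\frac{2^{d-1}((1-\delta)\log N)^{d}}{d!}\sum_{a\geq1}\frac{\mu(a)}{a^{d+1}}.
\]
Thus the expectations converge to the asserted limit.

\textbf{(ii)} If $k,k'$ are not parallel, then $Y_{k},Y_{k'}$ are independent. If they are parallel and distinct, and $n$ is large, they cannot both belong to $\Res$. Otherwise $k_{0}/q$ and $k_{0}'/q'$ would be distinct fractions with denominators at most $\log n$, both within $p_{2}$ of $(k/q)\cdot\alpha=(k'/q')\cdot\alpha$. By linearity we may assume $G\geq0$. Then all covariances are non-positive, and
\[
\operatorname{Var}\sum_{k}Y_{k}\leq\sum_{k}\E Y_{k}^{2}\leq C_{G}\,n^{d}/p_{1}=o(\ell_{N}^{2}).
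\]

\textbf{(iii)} By (\ref{Eq_First}), the $k$ with some $|k_{i}|\leq n$ contribute $O(n^{d-1}\log^{2}n)$ to the last expectation of the lemma. Given $k$, the $k'$ with $1/n\leq|k_{i}'/k_{i}|\leq n$ for some $i$ occupy $O(n^{d-1}\log n)$ dyadic blocks. So the sum of $\Pr[P_{k'}\leq p_{2}]$ over these $k'$ is $O(n^{-\delta}\log n)$. By (ii), only those not parallel to $k$ matter, and each of these events is independent of $1_{\{k\in\Res\}}/P_{k}$. The remaining contribution is therefore $O(\ell_{N}n^{-\delta}\log n)$.
\end{proof}

\noindent\textbf{The extremal profile.} The function $M$ can be computed by the classical duality argument of Favard.

\begin{lemma}[\textbf{Half circles are extremal}]\label{L_Const}
For $d\geq2$,
\[
\int_{0}^{1}M(\tau)\,d\tau=\frac{E_{d+1}}{2^{d+1}(d+1)!}\quad\text{and}\quad\max_{\tau}M(\tau)=\frac{E_{d}}{2^{d+1}d!}.
\]
\end{lemma}

\begin{proof}
Translating $I_{1}$, we may replace $[0,\tau]$ in (\ref{Eq_Conv}) by $J:=[-\tau/2,\tau/2]$. The derivative
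\[
F^{(d-1)}=(\delta_{u_{1}}-\delta_{v_{1}})\ast\cdots\ast(\delta_{u_{d-1}}-\delta_{v_{d-1}})\ast1_{I_{d}}
\]
is a sum of $2^{d-2}$ indicator functions minus another such sum. Hence $|F^{(d-1)}|\leq2^{d-2}$.

Let $w_{0}:=1_{J}-\tau$, and let $w_{l}$ be the primitive of $w_{l-1}$ with mean zero. By induction, $w_{l}$ is even and monotone on $[0,\frac12]$ for even $l$, while it is odd and of constant sign on $[0,\frac12]$ for odd $l$. Put $a:=w_{d-1}(\frac14)$ if $d-1$ is even, and $a:=0$ otherwise. Then $w_{d-1}-a$ is non-negative on a half circle and non-positive on its complement. Integration by parts gives
\[
\Big|\int_{J}F\Big|=\Big|\int_{\T}F^{(d-1)}(w_{d-1}-a)\Big|\leq2^{d-2}\int_{\T}|w_{d-1}-a|.
\]
If all $I_{l}$ have length $\frac12$, then $F^{(d-1)}=\pm2^{d-2}$ on two complementary half circles. So equality holds for a suitable position of such arcs.

For arcs of length $\frac12$, $F$ is a translate of
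\[
F_{0}(y):=2\sum_{j\geq1}\Big(\frac{\sin(\pi j/2)}{\pi j}\Big)^{d}\cos(2\pi jy).
\]
Up to an additive constant, $F_{0}$ is a convolution of symmetric decreasing functions on $\T$, so it is symmetric decreasing. Also, $F_{0}(y+\frac12)=-F_{0}(y)$. The best position is therefore the centered one, and
\[
M(\tau)=\int_{J}F_{0}=2\sum_{j\geq1}\Big(\frac{\sin(\pi j/2)}{\pi j}\Big)^{d}\,\frac{\sin(\pi j\tau)}{\pi j}\quad\text{for }\tau\in[0,1].
\]
This is maximal at $\tau=\frac12$. Both formulas now follow from (\ref{Eq_Euler}).
\end{proof}

\section{Entropy Inequalities and Uniform Cancellation}

To prove Theorem \ref{T_Cancel} we let $x=x(\alpha)\in\T^{d}$ be an \emph{arbitrary} measurable function of $\alpha$. The sign of a small divisor $\theta_{k}$ is decided by a few binary digits of $\alpha_{1}$. We will show that the phases $k\cdot x$, for $k$ in a large window, carry almost no information about these digits.

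For $c\in\Z$ let
\[
\G_{c}:=\sigma(\lfloor2^{c}\alpha_{1}\rfloor,\alpha_{2},\ldots,\alpha_{d}).
\]
We write $H(\,\cdot\mid\cdot\,)$ for conditional Shannon entropy in base $2$, and refer to \cite{CT} for its basic properties.

\head{Local descriptions of a point.} For $T\in\Z$, $b\in\mathbb{N}_{0}^{d}$, $\gamma\in\R^{d}$ and $\rho>0$ put
\[
U_{\gamma}^{\rho}(T,b):=\{m\gamma+y:\ m\in\Z,\ |m|\leq\rho2^{T},\ |y_{i}|\leq\rho2^{-b_{i}}\}\subseteq\T^{d}.
\]
These sets are symmetric, and $U_{\gamma}^{\rho}+U_{\gamma}^{\rho'}\subseteq U_{\gamma}^{\rho+\rho'}$. Moreover,
\begin{equation}
U_{\gamma}^{\rho}(T,b)\subseteq U_{\gamma'}^{2\rho}(T,b)\quad\text{if }|\gamma_{i}-\gamma_{i}'|\leq2^{-T-b_{i}}\text{ for all }i.\label{Eq_Compare}
\end{equation}
Define $\beta=\beta(T,b)$ by $\beta_{i}:=2^{-T-b_{i}}\lfloor2^{T+b_{i}}\alpha_{i}\rfloor$. It takes finitely many values, and is $\G_{c}$-measurable for $c\geq T+b_{1}$. For each of these values fix a \emph{net}, that is, a maximal subset of $\T^{d}$ in which no two distinct points differ by an element of $U_{\beta}^{1}(T,b)$. Nets are finite, and we enumerate them. Let $Z(T,b)$ be the first point of the net with $x-Z(T,b)\in U_{\beta}^{1}(T,b)$. It exists by maximality, and (\ref{Eq_Compare}) gives
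\begin{equation}
x-Z(T,b)\in U_{\alpha}^{2}(T,b).\label{Eq_Close}
\end{equation}
Below, $\mathbf{e}_{1},\mathbf{e}_{2}$ are the first two standard basis vectors.

\begin{lemma}[\textbf{Entropy of local descriptions}]\label{L_Entropy}
Let $T\leq|b|$ and $c\geq T+b_{1}$. Then
\begin{equation}
H(Z(T,b)\mid\G_{c})\leq|b|-T+C,\label{Eq_Size}
\end{equation}
while
\begin{equation}
H(Z(T,b)\mid Z(T',b'),\G_{c})\leq C\quad\text{if }T'\leq T\text{ and }b_{i}'\geq b_{i}\text{ for all }i.\label{Eq_Mono}
\end{equation}
Moreover, let $K\geq1$, $b^{l}:=b+K\mathbf{e}_{l}$ for $l=1,2$, and $b^{12}:=b+K\mathbf{e}_{1}+K\mathbf{e}_{2}$. Then
\begin{equation}
H(Z(T,b^{12})\mid Z(T,b^{1}),Z(T,b^{2}),\G_{c})\leq C\quad\text{if }c\geq T+b_{1}+K.\label{Eq_Join}
\end{equation}
\end{lemma}

\begin{proof}
\textbf{(i)} In each case we count the values which the variable can take, given the conditioning. Cut the ranges of $m$ and $y_{i}$ into pieces of length at most $2^{T}$ and $2^{-b_{i}}$, respectively. This shows that any translate of $U_{\beta}^{\rho}(T,b)$ contains at most $C_{\rho}$ points of the net. Next, let
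\[
R_{\rho}:=\#\{m\in\Z:|m|\leq\rho2^{T},\ \Vert m\alpha_{i}\Vert\leq\rho2^{-b_{i}}\text{ for all }i\}.
\]
Then $\E R_{\rho}\leq1+C_{\rho}2^{T-|b|}$, and hence $\E\log_{2}R_{\rho}\leq C_{\rho}$.

\textbf{(ii)} The translates of $U_{\beta}^{1/2}(T,b)$ by the points of the net are disjoint. This set is a union of at least $2^{T}$ boxes of volume $2^{-|b|}$, and no point is covered more than $R_{2}$ times. So the net has at most $2^{|b|-T}R_{2}$ points, which proves (\ref{Eq_Size}).

In the situation of (\ref{Eq_Mono}), we have $Z(T,b)\in Z(T',b')+U_{\beta}^{8}(T,b)$ by (\ref{Eq_Close}) and (\ref{Eq_Compare}). This leaves at most $C$ possibilities.

\textbf{(iii)} For (\ref{Eq_Join}) let $\beta:=\beta(T,b^{12})$, which is $\G_{c}$-measurable. As in (ii), $Z(T,b^{12})$ is among those points $z$ of its net which have two representations
\[
z=Z(T,b^{l})+m_{l}\beta+y^{l},\qquad|m_{l}|\leq8\cdot2^{T},\quad|y_{i}^{l}|\leq8\cdot2^{-b_{i}^{l}}\qquad(l=1,2).
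\]
Call these points candidates, and fix the representations for each of them. Then $(m_{1}-m_{2})\beta+y^{1}-y^{2}$ is the same element of $\T^{d}$ for all candidates. So any two values of $m_{1}-m_{2}$ differ by an integer counted in $R_{64}$, and there are at most $R_{64}$ such values.

If two candidates $z,\tilde z$ have the same value, then $y^{1}-\tilde y^{1}=y^{2}-\tilde y^{2}$ in $\T^{d}$. Hence $\Vert y_{i}^{1}-\tilde y_{i}^{1}\Vert\leq16\cdot2^{-b_{i}^{12}}$ for all $i$, and $z-\tilde z\in U_{\beta}^{16}(T,b^{12})$. By (i), the total number of candidates is at most $CR_{64}$.
\end{proof}

\noindent\textbf{Asymptotic independence.} These inequalities yield the key estimate. Its proof needs two different coordinates of $b$, and hence $d\geq2$.

\begin{proposition}[\textbf{Local descriptions do not predict digits}]\label{P_Info}
Let $K=K_{n}\rightarrow\infty$ be integers with $K=o(n)$, and let $x=x_{n}(\alpha)$ be arbitrary measurable functions. For $b\in\mathcal{B}_{n}:=\{0,\ldots,2n-1\}^{d}$ and $T:=|b|-K$ put
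\[
I(b):=H(Z(T,b)\mid\G_{T+b_{1}})-H(Z(T,b)\mid\G_{T+b_{1}+K}).
\]
Then $\sum_{b\in\mathcal{B}_{n}}I(b)=o(Kn^{d})$.
\end{proposition}

\begin{proof}
\textbf{(i)} For integers $i\geq1$ and $j\geq0$, say that a triple $(T,b,c)$ has \emph{type} $(i,j)$ if
\[
|b|-T=iK\quad\text{and}\quad c-T-b_{1}=jK.
\]
For each $b$ there is exactly one triple of each type. Let $\mathsf{h}_{n}(i,j)$ be the average over $b\in\mathcal{B}_{n}$ of $K^{-1}H(Z(T,b)\mid\G_{c})$, taken along triples of type $(i,j)$. It is non-increasing in $j$, and $0\leq\mathsf{h}_{n}(i,j)\leq i+C/K$ by (\ref{Eq_Size}). Since $K=o(n)$, translating $\mathcal{B}_{n}$ by $K\mathbf{e}_{1}$, by $K\mathbf{e}_{2}$, or by their sum changes the average by $o(1)$.

Passing to a subsequence, we may assume that $\mathsf{h}_{n}(i,j)\rightarrow\mathsf{h}(i,j)$ for all $i,j$. Put
\[
\mathsf{p}(i,j):=\mathsf{h}(i+1,j)-\mathsf{h}(i,j),\qquad\mathsf{q}(i,j):=\mathsf{h}(i,j)-\mathsf{h}(i,j+1)\geq0.
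\]
We have to show that $\mathsf{q}(1,0)=0$.

\textbf{(ii)} Let $(T,b,c)$ have type $(i,j)$. Abbreviate $Z:=Z(T,b)$, $Z^{l}:=Z(T,b^{l})$ and $Z^{12}:=Z(T,b^{12})$. The triple $(T,b^{2},c)$ has type $(i+1,j)$. By the chain rule and (\ref{Eq_Mono}),
\[
H(Z^{2}\mid\G_{c})-H(Z\mid\G_{c})=H(Z^{2}\mid Z,\G_{c})+O(1).
\]
So $\mathsf{p}(i,j)$ is the limit of the averages of $K^{-1}H(Z^{2}\mid Z,\G_{c})$. As conditioning reduces entropy,
\begin{equation}
0\leq\mathsf{p}(i,j+1)\leq\mathsf{p}(i,j).\label{Eq_A}
\end{equation}

If $j\geq1$, then $(T,b^{1},c)$ and $(T,b^{12},c)$ have types $(i+1,j-1)$ and $(i+2,j-1)$. By (\ref{Eq_Join}) and then (\ref{Eq_Mono}),
\[
H(Z^{12}\mid Z^{1},\G_{c})\leq H(Z^{2}\mid Z^{1},\G_{c})+C\leq H(Z^{2}\mid Z,\G_{c})+2C.
\]
Therefore
\begin{equation}
\mathsf{p}(i+1,j-1)\leq\mathsf{p}(i,j)\quad\text{for }j\geq1.\label{Eq_B}
\end{equation}

Finally, $(T-K,b,c)$ has type $(i+1,j+1)$. Using (\ref{Eq_Mono}) again, we see that $\mathsf{h}(i+1,j+1)-\mathsf{h}(i,j)$ is the limit of the averages of $K^{-1}H(Z(T-K,b)\mid Z,\G_{c})$. Hence
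\begin{equation}
\mathsf{h}(i+1,j+1)-\mathsf{h}(i,j)=\mathsf{p}(i,j+1)-\mathsf{q}(i,j)\quad\text{is non-increasing in }j.\label{Eq_C}
\end{equation}

\textbf{(iii)} By (\ref{Eq_A}) and (\ref{Eq_B}), $\mathsf{p}(i,0)$ decreases to a limit $\mathsf{p}_{\infty}\geq0$ as $i\rightarrow\infty$, and $\mathsf{p}(i,j)\geq\mathsf{p}(i+j,0)\geq\mathsf{p}_{\infty}$. Now (\ref{Eq_C}) gives, for every $j$,
\[
\mathsf{q}(i,0)\leq\mathsf{p}(i,1)-\mathsf{p}(i,j+1)+\mathsf{q}(i,j)\leq\mathsf{p}(i,0)-\mathsf{p}_{\infty}+\mathsf{q}(i,j).
\]
Since $\sum_{j}\mathsf{q}(i,j)\leq i$, the last term tends to $0$ as $j\rightarrow\infty$. Consequently, $\mathsf{q}(i,0)\rightarrow0$ as $i\rightarrow\infty$. On the other hand,
\[
\mathsf{q}(i+1,0)-\mathsf{q}(i,0)=\mathsf{p}(i,0)-\mathsf{p}(i,1)\geq0.
\]
Thus $\mathsf{q}(1,0)=0$.
\end{proof}

We are now ready for the

\begin{proof}[\textbf{Proof of Theorem \ref{T_Cancel}}]
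\textbf{(i)} Write $\varepsilon:=\varepsilon_{n}$, $\eta_{k}:=\varepsilon/r(k)$ and $X_{k}:=f_{k}(k\cdot\alpha)$. Then $|X_{k}|\leq1$, $\E|X_{k}|\leq2\eta_{k}$, and $\sum_{k}\eta_{k}\leq C\varepsilon n^{d}$.

Fix an integer $L\geq1$. By (\ref{Eq_Sums}) we can discard the $k$ with $\gcd(k)>L$ at a cost of $C\varepsilon n^{d}/L$, and we do so. There are measurable functions $x(\alpha)\in\T^{d}$ and $\xi(\alpha)\in\{\pm1,\pm i\}$ for which $\operatorname{Re}\big(\xi\sum_{k}X_{k}e(k\cdot x)\big)$ is at least half the supremum of the modulus of the remaining sum. It therefore suffices to prove
\begin{equation}
\limsup_{n\rightarrow\infty}\frac{1}{\varepsilon n^{d}}\Big|\sum_{k}\E[\xi X_{k}e(k\cdot x)]\Big|\leq C2^{-L}.\label{Eq_Goal}
\end{equation}

Let $K:=\lceil\max(\varepsilon^{-1/(d-1)},\sqrt{n})\rceil$. Then
\[
K=o(n),\qquad\varepsilon K^{d-1}\geq1,\qquad\log(1/\varepsilon)=o(K).
\]
With $K':=\lfloor K/(4d+4)\rfloor$, define windows
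\[
\mathcal{K}_{b}:=\{k:\ K'\leq b_{i}-t_{i}(k)<2K'\text{ for all }i\},\qquad b\in\mathcal{B}_{n}.
\]
For large $n$, each of our frequencies belongs to exactly $(K')^{d}$ windows.

\textbf{(ii)} Fix $b$, and let $T:=|b|-K$ and $Z:=Z(T,b)$. We first replace $x$ by $Z$. By (\ref{Eq_Close}), $x-Z=m\alpha+y$ with $|m|\leq2^{T+1}$ and $|y_{i}|\leq2^{1-b_{i}}$. For $k\in\mathcal{K}_{b}$ we have $|t(k)|\geq T+K/2$. So if $X_{k}\neq0$, then
\[
\Vert k\cdot(x-Z)\Vert\leq2^{T+1}\eta_{k}+\sum_{i}|k_{i}y_{i}|\leq C2^{-K'}.
\]

Next we replace $X_{k}$ by a martingale difference. Let $c_{k}:=t_{1}(k)+|t(k)|+\log_{2}(1/\varepsilon)$, so that
\[
2^{-d-1}|k_{1}|/\eta_{k}\leq2^{c_{k}}\leq|k_{1}|/\eta_{k},
\]
and put $\widetilde{X}_{k}:=\E[X_{k}\mid\G_{c_{k}+L}]-\E[X_{k}\mid\G_{c_{k}-L}]$. As a function of $\alpha_{1}$, the variable $X_{k}$ has variation at most $|k_{1}|$. Hence
\[
\E\big|X_{k}-\E[X_{k}\mid\G_{c_{k}+L}]\big|\leq2^{-c_{k}-L}|k_{1}|\leq C2^{-L}\eta_{k}.
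\]
Since $f_{k}$ is odd, it has a periodic primitive $F_{k}$ with $|F_{k}(\theta)|\leq\eta_{k}1_{\{\Vert\theta\Vert\leq\eta_{k}\}}$. For $c\geq0$, $\E[X_{k}\mid\G_{c}]$ equals $2^{c}/k_{1}$ times the increment of $F_{k}(k\cdot\alpha)$ over a dyadic interval of values of $\alpha_{1}$. Integrating over $\alpha_{2}$, and using $k_{2}\neq0$, we get
\[
\E\big|\E[X_{k}\mid\G_{c_{k}-L}]\big|\leq4\eta_{k}^{2}\,2^{c_{k}-L}/|k_{1}|\leq4\cdot2^{-L}\eta_{k}.
\]
(If $c_{k}<L$, the left-hand side is zero.) Altogether, for large $n$ and $k\in\mathcal{K}_{b}$,
\begin{equation}
\big|\E[\xi X_{k}e(k\cdot x)]-\E[\xi\widetilde{X}_{k}e(k\cdot Z)]\big|\leq C2^{-L}\eta_{k}.\label{Eq_Repl}
\end{equation}

\textbf{(iii)} Let $\mathcal{K}_{b,c}:=\{k\in\mathcal{K}_{b}:c_{k}=c\}$ and $S_{c}(z):=\sum_{k\in\mathcal{K}_{b,c}}\widetilde{X}_{k}e(k\cdot z)$. For every fixed $z$, this sum is $\G_{c+L}$-measurable and has conditional mean zero given $\G_{c-L}$.

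Let $Y_{c}$ be the number of those $k\in\mathcal{K}_{b,c}$ for which the atom of $\G_{c-L}$ containing $\alpha$ meets $\{\Vert k\cdot\alpha\Vert\leq\eta_{k}\}$. Then $Y_{c}$ is $\G_{c-L}$-measurable, $|S_{c}(z)|\leq2Y_{c}$ for all $z$, and
\[
Y_{c}\leq Y_{c}':=\#\{k\in\mathcal{K}_{b,c}:\Vert k\cdot\alpha\Vert\leq2^{L+d+2}\eta_{k}\}.
\]
The set $\mathcal{K}_{b,c}$ meets at most $K^{d-1}$ dyadic blocks, because $c$ and $t_{2},\ldots,t_{d}$ determine $t_{1}$. Hence $\E Y_{c}'\leq C_{L}\varepsilon K^{d-1}$. Each frequency is parallel to at most $2L$ frequencies, so that $\operatorname{Var}Y_{c}'\leq2L\,\E Y_{c}'$. Since $\varepsilon K^{d-1}\geq1$, we conclude that
\[
(\E Y_{c}^{2})^{1/2}\leq C_{L}\,\varepsilon K^{d-1}.
\]

Given $\G_{c-L}$, compare the joint law of $(Z,\xi)$ and $\lfloor2^{c+L}\alpha_{1}\rfloor$ with the product of its two marginals. Under the product, $\xi S_{c}(Z)$ has mean zero. The relative entropy of the joint law with respect to the product has expectation
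\[
I_{c}:=H(Z,\xi\mid\G_{c-L})-H(Z,\xi\mid\G_{c+L}).
\]
By Pinsker's inequality, the $L_{1}$-distance of two laws is at most $C$ times the square root of their relative entropy. Together with Cauchy--Schwarz this gives
\begin{equation}
|\E[\xi S_{c}(Z)]|\leq C\,(\E Y_{c}^{2})^{1/2}I_{c}^{1/2}\leq C_{L}\,\varepsilon K^{d-1}I_{c}^{1/2}.\label{Eq_Pinsker}
\end{equation}

\textbf{(iv)} For $k\in\mathcal{K}_{b}$ we have
\[
K/2\leq c_{k}-T-b_{1}\leq K-(d+1)K'+\log_{2}(1/\varepsilon).
\]
So for large $n$, all intervals $[c-L,c+L]$ with $\mathcal{K}_{b,c}\neq\varnothing$ lie in $[T+b_{1},T+b_{1}+K]$. Telescoping, and using $H(\xi)\leq2$, we find $\sum_{c}I_{c}\leq2L(I(b)+2)$. Summing (\ref{Eq_Pinsker}) over at most $K$ values of $c$ yields
\[
\Big|\sum_{k\in\mathcal{K}_{b}}\E[\xi\widetilde{X}_{k}e(k\cdot Z)]\Big|\leq C_{L}\,\varepsilon K^{d}\Big(\frac{I(b)+2}{K}\Big)^{1/2}.
\]
Now sum over $b\in\mathcal{B}_{n}$ and divide by $(K')^{d}$. By Cauchy--Schwarz and Proposition \ref{P_Info}, the result is $o(\varepsilon n^{d})$. In view of (\ref{Eq_Repl}), this proves (\ref{Eq_Goal}).
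\end{proof}

\section{Proof of the weak law}

We keep the notation of Section 3. Call a sequence of random variables $V_{N}\geq0$, which may depend on $\delta$, \emph{negligible} if there are events $\Omega_{N}$ with $\Pr[\Omega_{N}]\rightarrow1$ and
\[
\limsup_{N\rightarrow\infty}\E[V_{N}1_{\Omega_{N}}]/\ell_{N}\leq C\delta.
\]
In particular, sequences which are $O_{P}(n^{d})$ are negligible. We write $ku:=(k_{1}u_{1},\ldots,k_{d}u_{d})$.

\begin{proof}[\textbf{Proof of Theorem \ref{T_Main}}]
\textbf{(i)} We claim that
\begin{equation}
\sup_{B}\Big|D_{N}(\alpha,B)-\sum_{k\in\Res}\frac{\sigma_{k}\Psi(N\theta_{k};ku,kv)}{P_{k}}\Big|\quad\text{is negligible.}\label{Eq_Approx}
\end{equation}
Start from the expansion in Lemma \ref{L_Fourier}, and consider first the terms with $P_{k}>p_{3}$. Split them into $O(\log n)$ ranges $\varepsilon/2<P_{k}\leq\varepsilon$, where $\varepsilon\in[2p_{3},1]$ is a power of $2$. The functions
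\[
f_{k}(\theta):=\frac{\varepsilon\,W(k,\theta)}{k_{1}\cdots k_{d}\,\theta}\,1_{\{\varepsilon/2<r(k)|\theta|\leq\varepsilon\}}
\]
are odd and have variation at most $C$. Multiply out $A_{k}(B)$ and use $e(N\theta_{k})=e(k\cdot N\alpha)$. This shows that, for every $B$, one range contributes at most
\[
\frac{C}{\varepsilon}\sup_{x\in\T^{d}}\Big|\sum_{k}f_{k}(k\cdot\alpha)e(k\cdot x)\Big|.
\]
By Theorem \ref{T_Cancel}, this has expectation $o(n^{d})$, uniformly in $\varepsilon$. The total is $o(\ell_{N})$.

\textbf{(ii)} Now consider the terms with $P_{k}\leq p_{3}$. Dividing $(k_{0},k)$ by the greatest common divisor of its entries, we can write each such frequency as $jk'$, with $j\in\Z_{\ast}$ and $k'$ reduced, where $\theta_{jk'}=j\theta_{k'}$ and $P_{jk'}=|j|^{d+1}P_{k'}$.

The terms with $k'\notin\Res$ contribute at most $C\sum1/P_{k'}$. The sum extends over those $k'$ with $r(k')\leq2^{n}$ and $P_{k'}\leq p_{3}$ which satisfy one of
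\[
P_{k'}\leq p_{1},\qquad P_{k'}>p_{2},\qquad r(k')>N^{1-\delta},\qquad\gcd(k')>\log n.
\]
By (\ref{Eq_First}), with probability $1-O(n^{-\delta})$ none of them has $P_{k'}\leq p_{0}$. So (\ref{Eq_First}) and (\ref{Eq_Sums}) show that the sum is negligible.

If $k'\in\Res$ and $0<|j|\leq\log n$, then for large $n$ we have $\theta_{jk'}=j\theta_{k'}$, $P_{jk'}\leq p_{3}$ and $W(jk',\theta_{jk'})=1$. Moreover, $A_{jk'}(B)$ is $\sigma_{k'}/P_{k'}$ times the $j$th term of the series (\ref{Eq_Psi}) for $\Psi(N\theta_{k'};k'u,k'v)$. The terms with $|j|>\log n$, in either expansion, add up to at most $C(\log n)^{-d}\sum_{k'\in\Res}1/P_{k'}$. This is negligible too, and (\ref{Eq_Approx}) follows.

\textbf{(iii)} We next observe that the phases of the uncrowded resonances can be prescribed. Suppose that $q_{1},\ldots,q_{s}$ are integers with $|q_{1}|\geq n$ and $|q_{l+1}|\geq n|q_{l}|$, and let $y_{1},\ldots,y_{s}\in\T$. Every interval of length $2/|q_{l}|$ contains an interval of length $2/(n|q_{l}|)$ on which $\Vert q_{l}w-y_{l}\Vert\leq1/n$. By induction, every interval of length $2/n$ contains a point $w$ which satisfies all $s$ inequalities.

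Apply this in each coordinate. Given targets $u^{(k)},v^{(k)}\in\T^{d}$, we obtain $u\in[0,\frac12)^{d}$ and $v\in[\frac12,1)^{d}$ such that, for all uncrowded $k\in\Res$, the points $ku$ and $kv$ are within $1/n$ of $u^{(k)}$ and $v^{(k)}$ in every coordinate.

\textbf{(iv)} Choose the targets so that $\sigma_{k}\Psi(N\theta_{k};u^{(k)},v^{(k)})=M(N\theta_{k})$. As $\Psi$ is uniformly continuous, (\ref{Eq_Approx}) and Lemma \ref{L_LLN} show that $\Delta_{N}(\alpha)$ is at least
\[
\Sigma_{N}:=\sum_{k\in\Res}\frac{M(N\theta_{k})}{P_{k}},
\]
up to a negligible error. The reverse inequality, with a negligible error, is immediate from (\ref{Eq_Approx}). By Lemmas \ref{L_LLN} and \ref{L_Const},
\[
\Sigma_{N}/\ell_{N}\longrightarrow(1-\delta)^{d}(1-2\delta)\,c_{d}\quad\text{in probability.}
\]
Since $\delta$ can be arbitrarily small, Markov's inequality gives the first assertion.

\textbf{(v)} For the star discrepancy, keep $u=0$ and choose only $v$. For either sign, the same argument shows that $\sup_{v}\big(\pm D_{N}(\alpha,B)\big)$ differs by a negligible amount from
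\[
\sum_{k\in\Res}\frac{G_{\pm}(\sigma_{k},N\theta_{k})}{P_{k}},\quad\text{where }G_{\pm}(\sigma,\tau):=\max_{v}\big(\pm\sigma\Psi(\tau;0,v)\big).
\]
In both cases Lemma \ref{L_LLN} leads to the limit $c_{d}^{\ast}$. It is positive because $\Delta_{N}\leq2^{d}\Delta_{N}^{\ast}$.
\end{proof}

\section{An application}

\noindent\textbf{Typical rank-one lattice rules.} Let $N$ be prime. For $g\in(\Z/N\Z)^{d}$, the nodes of the \emph{rank-one lattice rule} generated by $(1,g)$ are the points $(m/N,mg/N)\in\T^{d+1}$, $0\leq m<N$. Let $\Delta(g,N)$ be their discrepancy, that is, the supremum over boxes $B\subseteq[0,1)^{d+1}$ of $|D(B)|$, where $D(B)$ is the number of nodes in $B$ minus $N\lambda(B)$.

\begin{theorem}[\textbf{Weak law for lattice rules of prime order}]\label{T_Lattice}
Let $d\geq2$, and let $g$ be uniformly distributed on $(\Z/N\Z)^{d}$. As $N\rightarrow\infty$ through the primes,
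\[
\frac{\Delta(g,N)}{(\log N)^{d}\log\log N}\longrightarrow\frac{E_{d}}{2\,(d!)^{2}\,\zeta(d+1)}\quad\text{in probability.}
\]
\end{theorem}

For three-dimensional rules the limit is $1/(8\zeta(3))$. Frequencies are now vectors $h=(h_{0},\ldots,h_{d})$, and $r(h):=\prod_{i=0}^{d}\max(1,|h_{i}|)$. Independence of non-parallel frequencies is replaced by the following count.

\begin{lemma}[\textbf{Few pairs are parallel modulo $N$}]\label{L_Pairs}
Consider vectors $h\in\Z^{d+1}$ with $r(h)\leq N$ and $\min_{i}|h_{i}|\geq N^{\delta}$. The number of pairs of such vectors which are linearly dependent modulo $N$, but not over $\mathbb{Q}$, is $O(n^{d}N^{1-\delta/2})$.
\end{lemma}

\begin{proof}
Let $(h,h')$ be such a pair, with $N$ large. Call $(i,j)$ \emph{large} if $|h_{i}h_{j}'|\geq N/2$. Each minor $h_{i}h_{j}'-h_{j}h_{i}'$ is a multiple of $N$. So if it is non-zero, then $(i,j)$ or $(j,i)$ is large.

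Two large pairs $(i,j),(i',j')$ with $i\neq i'$ and $j\neq j'$ would give $r(h)r(h')\geq N^{2+2\delta}/4$, since $d+1\geq3$. This is impossible. Hence all large pairs have the same first entry, or all have the same second entry. Call this entry $i$.

All minors not involving $i$ vanish. Thus $(h_{l})_{l\neq i}=aw$ and $(h_{l}')_{l\neq i}=a'w$ for an integer vector $w$ and coprime integers $a,a'$. Then $a'h_{i}-ah_{i}'$ is a non-zero multiple of $N$. Exchanging $h$ and $h'$ if necessary, we may assume that $|a'h_{i}|\geq N/2$. As $r(h)\leq N$, this implies
\[
2|a'|\geq\prod_{l\neq i}|h_{l}|\geq\max(|a|^{d},N^{\delta}).
\]
Given $i$ and $a'$, there are $O(Nn^{d}|a'|^{-d})$ choices for $h'$, and $O(|a'|^{1/d})$ choices for $a$. These data determine $h_{l}$ for $l\neq i$, and $h_{i}$ modulo $N$. Since $1/d-d\leq-3/2$, summation over $|a'|\geq N^{\delta}/2$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T_Lattice}}]
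\textbf{(i)} To make the model symmetric, take $g=(g_{0},\ldots,g_{d})$ uniform on $(\Z/N\Z)^{d+1}$, with nodes $mg/N$. Given $g_{0}\neq0$, an event of probability $1-1/N$, this is the original model. Let
\[
\Gamma:=\{h\in\Z^{d+1}:h\cdot g\equiv0\bmod N\},\qquad P_{h}:=r(h)/N.
\]

Apply step (i) of the proof of Lemma \ref{L_Fourier} in dimension $d+1$. There are $O(n^{d})$ remainder terms, each with $|j|=n$. As in step (ii) there, the sum of such a term over the nodes is at most $C$ times the number of $m$ mod $N$ with $\Vert mg_{i}/N\Vert\leq2^{-j_{i}}$ for all $i$. This number has expectation at most $1+N\prod_{i}(3\cdot2^{-j_{i}})\leq C$. Hence, uniformly in $B$,
\begin{equation}
D(B)=\sum_{0\neq h\in\Gamma}W(h)\,N\,\widehat{1_{B}}(h)+O_{P}(n^{d}),\qquad W(h):=\sum_{0<|j|\leq n}q_{j}(h).\label{Eq_LatF}
\end{equation}
Here $W(h)=0$ unless $P_{h}<1$, and $W(h)=1$ if $P_{h}\leq4^{-d-2}$. The $h$th term has modulus at most $1/P_{h}$.

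Each $h\neq0$ with $P_{h}<1$ belongs to $\Gamma$ with probability $1/N$. So with probability $1-O(n^{-\delta})$ no non-zero $h\in\Gamma$ has $P_{h}\leq p_{0}$. For any set $S$ of such frequencies,
\[
\E\sum_{h\in S\cap\Gamma}\frac{1}{P_{h}}=\sum_{h\in S}\frac{1}{r(h)}.
\]
Counting dyadic blocks, we see that each of the following classes has a negligible sum of $1/P_{h}$ over $\Gamma$: those $h$ with some $|h_{i}|<N^{\delta}$, those whose two largest coordinates have a ratio of modulus at most $N^{\delta}$, and those with $P_{h}\leq p_{1}$ or $p_{2}<P_{h}\leq p_{3}$.

\textbf{(ii)} We show that the terms with $P_{h}>p_{3}$ are negligible, uniformly in $B$. Let $V_{i}$ be the set of $h\in\Z_{\ast}^{d+1}$ with $p_{3}<P_{h}<1$ for which $k:=(h_{l})_{l\neq i}$ satisfies
\begin{equation}
r(k)>2\quad\text{and}\quad r(k)\max_{l}|k_{l}|\leq N^{1-\delta}.\label{Eq_Region}
\end{equation}
The second condition means $\max_{l}|k_{l}|\leq N^{-\delta}|h_{i}|/P_{h}$. So for large $N$ the sets $V_{0},\ldots,V_{d}$ are disjoint, and by (i) the frequencies which they miss are negligible. By symmetry it suffices to treat $V_{0}$, and we may assume that $g=(1,g')$ with $g'$ uniform on $\{0,\ldots,N-1\}^{d}$.

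Let $\vartheta_{k}\in[-\frac12,\frac12)$ represent $k\cdot g'/N$. For $h\in V_{0}\cap\Gamma$ we have $|h_{0}|<N/2$, and hence $h_{0}=-N\vartheta_{k}$. For dyadic $\varepsilon\in[2p_{3},1]$ and $k$ as in (\ref{Eq_Region}), put
\[
f_{k}(\theta):=\frac{\varepsilon\,W(N\theta,k)}{k_{1}\cdots k_{d}\,\theta}\,1_{\{\varepsilon/2<r(k)|\theta|\leq\varepsilon\}},
\]
where the formula for $W$ is used with a real first coordinate. Let $f_{k}:=0$ for all other $k$. These functions are odd and have variation at most $C$.

If $x_{0}\in[0,1]$ and $m:=\lfloor Nx_{0}\rfloor$, then $e(h_{0}x_{0})=e(-k\cdot mg'/N)+O(|\vartheta_{k}|)$. The total error caused by the $O$-term has expectation at most $C\sum_{k}r(k)^{-2}\leq C$. Apart from this error, the range $\varepsilon/2<P_{h}\leq\varepsilon$ of $V_{0}$ contributes at most
\begin{equation}
\frac{C}{\varepsilon}\sup_{x\in\T^{d}}\Big|\sum_{k}f_{k}(\vartheta_{k})e(k\cdot x)\Big|.\label{Eq_LatRange}
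\end{equation}

Now let $\alpha:=(g'+y)/N$, with $y$ uniform on $[0,1)^{d}$ and independent of $g'$. Then $\alpha$ is uniform on $[0,1)^{d}$, and $\Vert k\cdot\alpha-\vartheta_{k}\Vert\leq dN^{-\delta}/r(k)$ by (\ref{Eq_Region}). As $k\cdot\alpha$ is uniform on $\T$ and $f_{k}$ has bounded variation,
\[
\E|f_{k}(k\cdot\alpha)-f_{k}(\vartheta_{k})|\leq CN^{-\delta}/r(k).
\]
Theorem \ref{T_Cancel} therefore shows that (\ref{Eq_LatRange}) has expectation $o(n^{d})$, uniformly in $\varepsilon$, as required.

\textbf{(iii)} Let $S$ be the set of primitive $h\in\Z^{d+1}$ with $h_{0}>0$, $\min_{i}|h_{i}|\geq N^{\delta}$ and $p_{1}<P_{h}\leq p_{2}$, and let $\Res:=S\cap\Gamma$. If $0<|j|<N$, then $jh\in\Gamma$ iff $h\in\Gamma$. So we can group the terms of (\ref{Eq_LatF}) with $P_{h}\leq p_{3}$ into multiples of primitive vectors, exactly as in step (ii) of Section 5. By (i), primitive vectors outside $\pm S$ are negligible. Up to an error which is negligible uniformly in $B=\prod_{l=0}^{d}[u_{l},v_{l})$, we find that $D(B)$ equals
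\[
\sum_{h\in\Res}\frac{\operatorname{sgn}(h_{0}\cdots h_{d})}{P_{h}}\,\widetilde{\Psi}(hu,hv),\qquad
\widetilde{\Psi}(u,v):=\sum_{j\in\Z_{\ast}}\prod_{l=0}^{d}\frac{e(-ju_{l})-e(-jv_{l})}{2\pi ij}.
\]
The function $\widetilde{\Psi}$ is $\Psi$ with $\tau=v_{0}-u_{0}$, and with $u_{1},v_{1}$ translated by $v_{0}$. Its extreme values are therefore $\pm\max_{\tau}M(\tau)$.

\textbf{(iv)} Let $\Sigma_{N}:=\sum_{h\in\Res}1/P_{h}$. M\"obius inversion and comparison with an integral give
\[
\E\Sigma_{N}=\sum_{h\in S}\frac{1}{r(h)}\sim(1-(d+1)\delta)^{d}(1-2\delta)\,\kappa_{d}\,\ell_{N}.
\]
Distinct $h,h'\in S$ are linearly independent over $\mathbb{Q}$. So the events $\{h\in\Gamma\}$ and $\{h'\in\Gamma\}$ are independent unless the pair is counted in Lemma \ref{L_Pairs}. Hence
\[
\operatorname{Var}\Sigma_{N}\leq Cn^{d}/p_{1}+O(n^{d}N^{-\delta/2}/p_{1}^{2})=o(\ell_{N}^{2}).
\]

Define crowded vectors as in Section 3. Given $h$, there are $O(p_{2}Nn^{d-1}\log n)$ vectors $h'\in S$ with $1/n\leq|h_{i}'/h_{i}|\leq n$ for some $i$. Using Lemma \ref{L_Pairs} once more,
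\[
\E\sum_{h\text{ crowded}}\frac{1}{P_{h}}=O(\ell_{N}n^{-\delta}\log n)+O(n^{d}N^{-\delta/2}/p_{1})=o(\ell_{N}).
\]

Prescribing the phases of the uncrowded vectors as in step (iii) of Section 5, we conclude that $|\Delta(g,N)-\Sigma_{N}\max_{\tau}M(\tau)|$ is negligible. Letting $\delta\searrow0$ shows that $\Delta(g,N)/\ell_{N}\rightarrow\kappa_{d}\max_{\tau}M(\tau)$ in probability. By Lemma \ref{L_Const}, this is the asserted constant.
\end{proof}

\end{document}
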